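\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{introthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\def\quot{/\!\!/}
\def\KK{{\mathbb K}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\OO{{\mathcal O}}
\def\Zb{{\overline Z}}
\def\Aut{\operatorname{Aut}}
\def\Spec{\operatorname{Spec}}
\def\Hom{\operatorname{Hom}}
\def\tr{\operatorname{tr}}

\begin{document}
\title{Demushkin's Theorem in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a torus $T$ act effectively on a toric variety $X$, and suppose
that the ring of invariant functions has dimension at most two; this
holds whenever $\dim(T) \ge \dim(X)-2$. We show that $T$ is conjugate
in $\Aut(X)$ to a subtorus of the big torus if and only if no two
multiple curves of the quotient map meet in more than one point.
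There is no further assumption on $X$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a (normal) toric variety over an algebraically closed field
$\KK$ of characteristic zero, and let a torus $T$ act effectively on
$X$. The toric linearization problem asks whether an automorphism of
$X$ conjugates $T$ into the big torus $T_X$. The answer is known to be
yes in the following cases:
\begin{itemize}
\item If $\dim(T)=\dim(X)$, by Demushkin~\cite{De},
  Gubeladze~\cite{Gu} and Berchtold~\cite{Be}.
\item If $\dim(T)=\dim(X)-1$ and $X$ has neither torus factors nor
  ``small holes'', by Berchtold and Hausen~\cite{BeHa}. For $X=\KK^n$
  this is due to Bia\l ynicki-Birula~\cite{BB}.
\item If $X=\CC^3$, see~\cite{KKMR}. If $X=\CC^n$ and the quotient is
  a curve, see~\cite{KrSc}. If $X=\CC^n$, $\dim(T)=n-2$ and the fixed
  point set is infinite, see~\cite{KoRu1}.
\end{itemize}

We give a necessary and sufficient criterion in codimension two, valid
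for all toric varieties. In fact, only the dimension of
$$ Y := \Spec \OO(X)^T $$
matters, and this is at most $\dim(X)-\dim(T)$. If $Y$ is a surface,
we call an irreducible curve $L\subset Y$ {\em multiple}, of
multiplicity $\alpha\ge 2$, if exactly one prime divisor of $X$
dominates $L$, and a local equation of $L$ vanishes to order $\alpha$
along that divisor. Our result is the following, see
Theorem~\ref{result}.

\begin{introthm}
Let a torus $T$ act effectively on a toric variety $X$.
\begin{enumerate}
\item If $\dim(Y)\le 1$, then $T$ is conjugate in $\Aut(X)$ to a
  subtorus of $T_X$.
\item If $\dim(Y)=2$, then $T$ is conjugate in $\Aut(X)$ to a subtorus
  of $T_X$ if and only if any two distinct multiple curves have at
  most one point in common. It suffices to test pairs of affine lines
  with coprime multiplicities.
\end{enumerate}
\end{introthm}

The first part contains the theorem of~\cite{BeHa}, freed from both
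assumptions on $X$. For affine space we obtain that a diagonalizable
group action on $\CC^n$ with quotient of dimension at most two is
linearizable as soon as it is topologically linearizable, see
Corollary~\ref{topological}. An example in Section~\ref{section4}
shows that the condition in (2) cannot be dropped and that absence of
multiple divisors no longer suffices when $\dim(Y)=3$. We do not
determine the smallest dimension of $X$ in which the condition can
fail. In particular, $\KK^4$ and the toric threefolds not covered by
Corollary~\ref{threefolds} remain undecided in this respect.

The closest earlier work concerns tori of codimension two acting on
contractible affine varieties. Koras and Russell~\cite{KoRu2} found
that, in dimension three, the difficult actions are governed by a pair
of lines in the quotient surface. Liendo and Petitjean~\cite{LiPe}
extended this description to higher dimensions, and deduced that a
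fully hyperbolic codimension two action on $\CC^n$ is linearizable or
a bicyclic cover of a linear one. We use the same pair of lines. To
reach the theorem, we have to allow disconnected groups, orbits of any
codimension, torus factors and small holes.

The proof has three steps. As in~\cite{BeHa}, we begin by lifting the
action to Cox's quotient presentation, see Section~\ref{section1}. In
Section~\ref{section2} we decide when the resulting diagonalizable
group action is linearizable. In Section~\ref{section3} we apply this
to an extended Rees algebra, which forces the new coordinates to
respect the holes and hence to descend to $X$.

\section{Lifting the action}
\label{section1}

Write $X=X_0\times(\KK^*)^r$, where $X_0$ has no torus factor. Cox's
construction~\cite{Co}, applied to $X_0$, provides
$$
\Zb=\KK^m\times(\KK^*)^r, \qquad
R:=\OO(\Zb)=\KK[s^{\pm}][z_1,\ldots,z_m],
$$
where $\KK[s^\pm]:=\KK[s_1^{\pm1},\ldots,s_r^{\pm1}]$, together with
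an open set $Z\subset\Zb$ and a good quotient $q\colon Z\to X$ by a
closed subgroup $H\subset(\KK^*)^m$. The irreducible components
$E_1,\ldots,E_k$ of $\Zb\setminus Z$ are defined by the vanishing of
some of the $z_i$. Over the smooth locus $U\subset X$, the map $q$ is
a principal $H$-bundle, and $\Zb\setminus q^{-1}(U)$ has codimension
at least two.

Eigenfunctions of a diagonalizable group are called {\em homogeneous}.
We need the following variant of~\cite[Proposition~1.2]{BeHa}.

\begin{prop}\label{lift}
Let a torus $T$ act on $X$. Then the $H$-action on $\Zb$ extends to an
action of a diagonalizable group $G$ with $G/H=T$ such that $Z$ and
all $E_j$ are $G$-stable, $q$ is equivariant, and all $s_j$ are
homogeneous.
\end{prop}

\begin{proof}
Decompose $H$ into factors $\KK^*$ and $\mu_d$. Accordingly,
$q^{-1}(U)$ is a fiber product of principal bundles over $U$. Each of
them is either the complement of the zero section in a line bundle
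$\mathcal L$, or the set of $d$-th roots in $\mathcal L$ of a nowhere
vanishing section $\sigma$ of $\mathcal L^d$. Choose a
$T$-linearization of $\mathcal L$, see~\cite[2.4]{KKLV}. In the first
case $T\times\KK^*$ acts on the principal bundle. In the second case,
$(t\cdot\sigma)/\sigma$ is a unit on $T\times U$ which equals one for
$t=1$; by Rosenlicht's lemma it is a character $\xi(t)$. Then the
subgroup of $T\times\KK^*$ given by $\xi(t)c^d=1$ acts on the
principal bundle.

Let $G$ be the fiber product of these groups over $T$. It acts on
$q^{-1}(U)$, hence on $\Zb=\Spec\OO(q^{-1}(U))$. By~\cite{Su},
$T$-stable affine open sets $V$ cover $X$. As $q^{-1}(V)$ is affine,
its complement in $\Zb$ is a divisor. This divisor is the closure of
its intersection with $q^{-1}(U)$, so it is $G$-stable. Thus $Z$ is
$G$-stable. The remaining assertions follow from $G=G^0H$, since
$G^0$ and $H$ both preserve each $E_j$ and each line $\KK s_j$.
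\end{proof}

\section{Diagonalizable groups with small quotients}
\label{section2}

Let a diagonalizable group $G$ act on a normal variety $W$ such that
$Y=\Spec\OO(W)^G$ is a surface. An irreducible curve $L\subset Y$ is
{\em multiple}, of multiplicity $\alpha\ge2$, if the prime divisors of
$W$ dominating $L$ form a single $G$-orbit and a local equation of $L$
has order $\alpha$ along them. We call an action {\em exceptional} if
$Y$ is a surface containing two distinct multiple curves with more
than one common point.

\begin{lemma}\label{necessary}
If $W\to Y$ is equivariant for some torus having a dense orbit in $Y$,
then the $G$-action is not exceptional.
\end{lemma}

\begin{proof}
The map is flat with reduced fibers over a dense open set, and hence
over the dense orbit. So multiple curves are boundary curves of the
affine toric surface $Y$. Two such curves meet in at most one point.
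\end{proof}

Now let $G$ act on $\Zb=\KK^m\times(\KK^*)^r$ such that all $s_j$ are
homogeneous. We call the action {\em linearizable} if
$R=\KK[s^\pm][f_1,\ldots,f_m]$ with homogeneous $f_i$.

\begin{prop}\label{dichotomy}
Suppose that $Y=\Zb\quot G$ has dimension at most two and that the
action is not linearizable. Then $Y$ is a surface containing two
multiple curves which are affine lines, have coprime multiplicities
and meet in more than one point. If $r=0$, then moreover some finite
subgroup of $G$ has a disconnected fixed point set.
\end{prop}

All data are defined over a countable algebraically closed field.
Linearizability and the finitely many multiple curves are unaffected
by extensions of algebraically closed fields. So we take $\KK=\CC$ in
this section. We use the following known results.
\begin{enumerate}
\item[(A)] If the product of a torus and a finite abelian $p$-group
  acts on a smooth contractible affine variety, then the fixed point
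  set is smooth and $\ZZ/p$-acyclic. In particular it is nonempty,
  connected and $\QQ$-acyclic. This is Smith theory,
  see~\cite[Chapter~III]{Br}.
\item[(B)] A two-dimensional quotient of $\CC^m$ by an algebraic
  action of a reductive group is isomorphic to $\CC^2/\Gamma$ with a
  finite group $\Gamma\subset{\rm GL}_2(\CC)$, see~\cite{Gur}
  and~\cite{GKR}.
\item[(C)] Every closed curve in $\CC^2$ isomorphic to $\CC$ is the
  zero set of a coordinate~\cite{AM},~\cite{Suz}. Reductive group
  actions on $\CC$ and $\CC^2$ are linearizable~\cite{Ka}.
\item[(D)] If $G$ acts diagonally on $\CC^n\times(\CC^*)^r$, then
  every $G$-vector bundle on this variety has a basis of homogeneous
  sections, see~\cite{MMP} for $r=0$ and~\cite[Theorem~1.4]{KrRa} in
  general.
\end{enumerate}

Note also that a generator $f$ of a $G$-stable principal ideal of $R$
is homogeneous. Indeed, $(g\cdot f)/f$ is a scalar times a Laurent
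monomial in $s$, and its exponent defines a homomorphism $G\to\ZZ^r$,
which must be trivial.

The first reduction goes back to Bass and Haboush~\cite{BaHa}.

\begin{lemma}\label{bundle}
Let $\lambda$ be a one-parameter subgroup of $G$ without negative
weights on $R$. Then its fixed point set $W$ is smooth and factorial,
and $\Zb$ is a $G$-vector bundle over $W$. The actions on $\Zb$ and
$W$ have the same quotient and the same multiple curves. If $\OO(W)$
is a polynomial ring over $\CC[s^\pm]$ in homogeneous variables, then
so is $R$.
\end{lemma}

\begin{proof}
Write $R=R_0\oplus R_+$ according to the weights of $\lambda$. The
ring $R_0=\OO(W)$ contains all divisors in $R$ of its nonzero
elements, so it is factorial. As a fixed point set, $W$ is smooth, and
thus $R_+/R_+^2$ is projective over $R_0$. A $G$-equivariant
$R_0$-linear splitting of $R_+\to R_+/R_+^2$ gives a homomorphism
${\rm Sym}_{R_0}(R_+/R_+^2)\to R$. It is surjective by induction on
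the weight, and injective by dimension. The rest follows from
$R^G=R_0^G$ and~(D).
\end{proof}

Assume now $r=0$ and $\dim(Y)\le2$. The fixed point set of $G^0$ is
smooth, $\QQ$-acyclic and closed in $\CC^m\quot G^0$. So it is a
point, a line or, by (B), a plane. By (C), the group $G$ has a fixed
point $o$.

Choose homogeneous local coordinates $x_1,\ldots,x_m$ at $o$, numbered
so that $x_1,\ldots,x_n$ are those occurring in invariant monomials.
Their weights are the ones in the largest linear subspace of the cone
spanned by all the weights. Hence some one-parameter subgroup
$\lambda$ has weight zero on $x_1,\ldots,x_n$ and positive weight on
the other $x_i$. Since $R\subset\CC[[x_1,\ldots,x_m]]$,
Lemma~\ref{bundle} applies. Its variety $W$ is a retract of $\CC^m$,
so it is contractible and has only constant units.

For the next two lemmas, replace $G$ by its image in $\Aut(W)$. Let
$\pi\colon W\to Y$ be the quotient map, $y:=\pi(o)$,
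$x=(x_1,\ldots,x_n)$, and
$$
M:=\{a\in\ZZ^n;\; x^a \text{ is invariant}\},\qquad
M_+:=M\cap\ZZ^n_{\ge0}.
$$
Then $G$ is the subgroup of $(\CC^*)^n$ annihilating $M$, and $M_+$
contains a vector with all entries positive. By Luna's slice
theorem~\cite{Lu}, we have $\widehat\OO_{Y,y}=\CC[[x]]^G$; thus $M$
has rank $\dim(Y)$. The linear forms $v_i\colon M\to\ZZ$,
$a\mapsto a_i$, are nonzero and span a strictly convex cone $\sigma$.
A homogeneous function not vanishing at $o$ is invariant. Therefore:
\begin{enumerate}
\item[$(\dagger)$] A $G$-stable hypersurface of $W$ avoiding $o$ is
  the inverse image of a hypersurface of $Y$ avoiding $y$.
\end{enumerate}

From now on the $x_i$ may be homogeneous formal coordinates. We call
them {\em adapted} if there is a homomorphism $M\to\CC(Y)^*$,
$a\mapsto e^a$, such that the $e^a$ with $a\in M_+$ form a basis of
$\OO(Y)$ and every $e^a/x^a$ is a unit of $\CC[[x]]$.

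\begin{lemma}\label{adapted}
If adapted coordinates exist, then $\OO(W)$ is a polynomial ring in
homogeneous variables.
\end{lemma}

\begin{proof}
Fix $a\in M_+$ with positive entries. The prime ideal
$x_i\CC[[x]]\cap\OO(W)$ is $G$-stable and contains $e^a$. By flatness
of completion it has height one. So it is generated by a homogeneous
prime $f_i$. All components of the zero set of $e^a$ in $Y$ contain
$y$. By $(\dagger)$, every prime factor of $e^a$ in $\OO(W)$ vanishes
at $o$, and hence is one of the $f_i$. As completion preserves
reducedness, $f_i$ is a unit of $\CC[[x]]$ times a product of distinct
variables.

We claim that $f_i$ is a unit times $x_i$. Otherwise $x_j$ divides
$f_i$ for some $j\ne i$, and then $x_i$ and $x_j$ divide the same
elements of $\OO(W)$. Suppose that $v_i$ lies in the cone spanned by
the other $v_l$. This relation gives a one-parameter subgroup of $G$
with negative weight on $x_i$ and nonnegative weights on the other
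$x_l$. Take a homogeneous $g\in\OO(W)$ which agrees with $x_i$ to
first order. All monomials of $g$ have negative weight, so $g$ is a
unit times $x_i$. This is a contradiction, and the same argument
applies to $v_j$. Thus $v_i$ and $v_j$ span different extremal rays of
$\sigma$. Then some $b\in M_+$ has $b_i>0=b_j$, and $e^b$ gives a
contradiction. The claim follows.

For $b\in M_+$, the function $e^b$ divides a power of $e^a$. Hence it
is a scalar multiple of $f^b$. So the invariants of
$\OO(W)[1/e^a]$ are Laurent polynomials in the $f_i$. Since the
weights of the $f_i$ generate the character group of $G$, all elements
of $\OO(W)$ are Laurent polynomials in the $f_i$. They are also power
series in the $f_i$, which are local coordinates at $o$. Thus
$\OO(W)=\CC[f_1,\ldots,f_n]$.
\end{proof}

\begin{lemma}\label{surface}
Let $\dim(Y)=2$, and suppose that there are no adapted coordinates.
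Then $Y$ contains two multiple curves as in
Proposition~\ref{dichotomy}, and some finite subgroup of $G$ has a
disconnected fixed point set in $W$.
\end{lemma}

\begin{proof}
{\em Step 1: the quotient.} By (B), we have $Y=\CC^2/\Gamma$, and we
may assume that $\Gamma$ acts freely outside the origin. We may also
assume that $y$ is the image $y'$ of the origin. For trivial $\Gamma$,
use a translation. For nontrivial $\Gamma$, suppose $y\ne y'$. By
$(\dagger)$, the fiber $\pi^{-1}(y')$ contains no divisor, so its
complement is simply connected. Hence $\pi$ lifts to
$\widetilde\pi\colon W\to\CC^2$. For $g\in G$ we have
$\widetilde\pi\circ g=\gamma\circ\widetilde\pi$ with some
$\gamma\in\Gamma$, and $\gamma=1$ because it fixes
$\widetilde\pi(o)\ne0$. So $\widetilde\pi$ induces a section of
$\CC^2\to Y$, which is absurd.

Let $\varrho_1,\varrho_2\in\Hom(M,\ZZ)$ be the primitive generators of
the extremal rays of $\sigma$. They embed $M$ into $\ZZ^2$, and
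$$ x^a=U_1^{\varrho_1(a)}U_2^{\varrho_2(a)} $$
presents $\CC[[x]]^G$ as the ring of invariants in $\CC[[U_1,U_2]]$ of
the group $\Hom(\ZZ^2/M,\CC^*)$, which contains no reflections. By
uniqueness of the universal cover of the punctured spectrum, we may
identify this group with $\Gamma$, and $\CC[[U_1,U_2]]$ with
$\widehat\OO_{\CC^2,0}$. If there are $\Gamma$-homogeneous polynomial
coordinates $u_1,u_2$ on $\CC^2$ such that both $u_j/U_j$ are units,
then $e^a:=u_1^{\varrho_1(a)}u_2^{\varrho_2(a)}$ shows that $x$ is
adapted.

Let $I_j$ be the set of those $i$ for which $v_i=n_i\varrho_j$ with
some $n_i>0$. Call $j$ {\em plain} if $I_j=\{i\}$ and $n_i=1$, and
{\em special} otherwise.

\smallskip
{\em Step 2: special indices.} Let $j$ be special. Then $G$ contains
$$
G_j:=\Bigl\{g\in(\CC^*)^n;\; g_i=1 \text{ for } i\notin I_j,\
\prod_{i\in I_j}g_i^{n_i}=1\Bigr\}.
$$
Let $P_j$ be the identity component of $G_j$ if $|I_j|\ge2$, and any
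subgroup of prime order otherwise. It acts nontrivially on $x_i$
exactly for $i\in I_j$. By (A), the fixed point set $F_j\subset W$ of
$P_j$ is smooth, irreducible and $\QQ$-acyclic. At $o$ it is given by
$x_i=0$, $i\in I_j$. In particular it does not depend on the choice of
$P_j$.

The set $L_j:=\pi(F_j)\cong F_j\quot G$ is a closed normal curve,
whose germ at $y$ is the image of $U_j=0$. The image of the
fundamental group of $F_j$ has finite index in that of $L_j$. So
$H^1(L_j,\QQ)=0$, and $L_j\cong\CC$. The reduced inverse image
$\widetilde L_j\subset\CC^2$ is smooth, and all its components contain
the origin. So it is irreducible. Away from the origin it is a finite
\'etale cover of $\CC^*$, whence $\widetilde L_j\cong\CC$.

By (C), there are coordinates $u_j,v$ vanishing at the origin with
$\widetilde L_j=V(u_j)$. Here $u_j$ is $\Gamma$-homogeneous and
$u_j/U_j$ is a unit. Since $\Gamma$ preserves $u_j\CC[u_j]$ and
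$u_j\CC[u_j]+\CC v$, we may take $v$ homogeneous as well.

\smallskip
{\em Step 3: plain indices.} Suppose that $2$ is plain, say
$I_2=\{n\}$. Let $h(U_1)$ be a power series such that $U_2+h(U_1)$ is
$\Gamma$-homogeneous. Each monomial $U_1^l/U_2$ of $h/U_2$ equals
$x^b$ for some $b\in M$ with $b_n=-1$. The other entries of $b$ tend
to infinity with $l$. So, if the order of $h$ is large, then
$x_n(1+h/U_2)$ is a homogeneous power series agreeing with $x_n$ to
first order. Using it in place of $x_n$ keeps $U_1$ and replaces $U_2$
with $U_2+h(U_1)$.

Let $u,v$ be $\Gamma$-homogeneous coordinates on $\CC^2$ vanishing at
the origin, such that $u=0$ is transversal to $U_2=0$. By Weierstrass
preparation, $U_2$ is a unit times a $\Gamma$-homogeneous series
$v-\varphi(u)$. Truncating $\varphi$ at high order gives a homogeneous
polynomial $u_2$ such that $u,u_2$ are coordinates. Again by
preparation, $u_2$ is a unit times a series $U_2+h(U_1)$ as above. So
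we can change $x_n$ to make $u_2/U_2$ a unit.

If $1$ is special, apply this with $u=u_1$ from Step~2. If $1$ is
plain, start with the linear parts of $U_1,U_2$, apply the procedure
with the indices interchanged to obtain $u_1$, and then apply it with
$u=u_1$. Both times we arrive at adapted coordinates. By our
hypothesis and symmetry, both indices must be special.

\smallskip
{\em Step 4: the two lines.} Suppose $L_1\cap L_2=\{y\}$. Then $u_1$
has a single, simple zero on $\widetilde L_2\cong\CC$, so it maps
$\widetilde L_2$ isomorphically onto $\CC$. In the coordinates $u_1,v$
the curve $\widetilde L_2$ is thus a graph. Hence $u_1,u_2$ are
coordinates and $x$ is adapted, contrary to the hypothesis.

So the finite set $L_1\cap L_2=\pi(F_1\cap F_2)$ has more than one
point. Consequently the fixed point set $F_1\cap F_2$ of $P_1P_2$ is
disconnected. By (A), the groups $P_1,P_2$ are finite and of different
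orders, however they were chosen. This means that $I_j=\{i_j\}$ and
that the numbers $\alpha_j:=n_{i_j}\ge2$ are coprime.

It remains to see that $L_1$, and likewise $L_2$, is multiple. Put
$d:=|\Gamma|$. The function $u_j^d$ on $Y$ has divisor $dL_j$. In
$\CC[[x]]$, the function $u_1^d$ is a unit times $x^b$, where
$\varrho_1(b)=d$ and $\varrho_2(b)=0$; symmetrically for $u_2^d$. By
$(\dagger)$, every component of the zero set of $u_1^d$ in $W$
contains $o$, and thus has a branch $x_i=0$. If $i\ne i_1$, then $x_i$
divides $u_2^d$, and the component maps into $L_1\cap L_2$. So only
$F_1$ dominates $L_1$. The order of $u_1^d$ along $F_1$ is
$b_{i_1}=\alpha_1d$. Thus $L_1$ has multiplicity $\alpha_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{dichotomy}]
First let $r=0$. If $Y$ is a point, then so is $W$. If $Y$ is a curve,
then $Y\cong\CC$, since it is normal, affine and dominated by $\CC^m$.
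A coordinate on $Y$ vanishing at $y$ shows that $x$ is adapted. Thus
Lemmas~\ref{bundle}, \ref{adapted} and~\ref{surface} give the two
curves. The inverse image of $P_1P_2$ in the original group contains
$\lambda$, so its fixed point set in $\CC^m$ is $F_1\cap F_2$. As
torsion elements are dense, a finite subgroup has the same fixed point
set.

Now let $r>0$. Write $B:=(\CC^*)^r$, let $G'\subset G$ be the kernel
of the action on $B$, and let $\Zb_b\cong\CC^m$ be the fiber over
$b\in B$.

Suppose that $G$ is transitive on $B$. Then $\Zb=G\times_{G'}\Zb_1$,
and the $G'$-action on $\Zb_1$ has the same quotient and the same
multiple curves. Any $G'$-homogeneous coordinates on $\Zb_1$ extend to
$G$-homogeneous functions $f_i$ on $\Zb$. The map
$(f,s)\colon\Zb\to\CC^m\times B$ is bijective, hence an isomorphism.
So this case reduces to $r=0$.

Suppose that $G$ is not transitive on $B$. We show that the action is
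linearizable. The map $\Zb\quot G'\to B$ is flat, and its fibers
$\Zb_b\quot G'$ have dimension $\dim(Y)-\dim(B/G)\le1$. By the case
$r=0$, each $\Zb_b$ is a $G'$-module. The fixed point set of $G'$ is
smooth over $B$ with nonempty connected fibers, so it is connected.
Hence all $\Zb_b$ are isomorphic to the same module $V$. Choose a
one-parameter subgroup $\lambda$ of $G'$ for $V$ as before. It has no
negative weights on $R$, so Lemma~\ref{bundle} applies. The fibers
$W_b$ of $W\to B$ are isomorphic to $V^\lambda=\CC^n$, and some
$G'$-invariant monomial involves all of $x_1,\ldots,x_n$. If $n=0$,
then $W=B$ and we are done.

If $n=1$, then $\OO(W)$ is a factorial ring between $\CC[s^\pm]$ and
$\CC[s^\pm][z]$, of transcendence degree one over the former. Any such
ring has the form $\CC[s^\pm][f]$, see~\cite[Theorem~4.1]{AEH}. The
group $G$ preserves $\CC[s^\pm]+\CC[s^\pm]f$ and multiplies the class
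of $f$ modulo $\CC[s^\pm]$ by units. As for principal ideals, this
class is homogeneous, so $f$ can be chosen homogeneous.

If $n\ge2$, then the lattice of invariant Laurent monomials has rank
one. So for each $i$ there is a one-parameter subgroup $\lambda_i$ of
$G'$ whose weight is negative on $x_i$ and nonnegative on the other
$x_l$. The common zero set in $W$ of all functions of negative
$\lambda_i$-weight is $G$-stable and meets each $W_b$ in the
hyperplane $x_i=0$. It therefore has exactly one component of
codimension one, defined by a homogeneous $f_i$. The restriction of
$f_i$ to $W_b$ is $c_bx_i^l$ with $c_b\ne0$, and comparing weights
shows that $l$ does not depend on $b$. We have $l\ge1$ because $f_i$
has zeros. We have $l\le1$ because $f_i$ divides a function of
negative weight restricting to $x_i$. Thus
$(f,s)\colon W\to\CC^n\times B$ is bijective, hence an isomorphism.
\end{proof}

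\begin{coro}\label{topological}
An action of a diagonalizable group $G$ on $\CC^m$ with
$\dim(\CC^m\quot G)\le2$ is linearizable if and only if no finite
subgroup has a disconnected fixed point set. In particular, it is
linearizable if it is topologically conjugate to a linear action.
\end{coro}

\section{Proof of the criterion}
\label{section3}

\begin{thm}\label{result}
Let a torus $T$ act effectively on a toric variety $X$, and suppose
that $Y=\Spec\OO(X)^T$ has dimension at most two. The following are
equivalent:
\begin{enumerate}
\item $T$ is not conjugate in $\Aut(X)$ to a subtorus of $T_X$.
\item The action is exceptional.
\item $Y$ is a surface containing two multiple curves which are affine
  lines, have coprime multiplicities and meet in more than one point.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (3) implies (2), and (2) implies (1) by
Lemma~\ref{necessary}. Assume that (3) fails. We have to conjugate $T$
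into $T_X$.

Take $G$ as in Proposition~\ref{lift}. Let $J_j\subset R$ be the ideal
of $E_j$, and let $\nu_j$ be the $J_j$-adic valuation; it is
$G$-invariant. With new variables $a_1,\ldots,a_k,b_1,\ldots,b_k$, set
$$
\widetilde R:=\bigoplus_{\mu,\mu'\in\ZZ^k}
\{f\in R;\ \nu_j(f)\ge\max(-\mu_j,-\mu'_j)\text{ for all }j\}\,
a^\mu b^{\mu'}.
$$
Since the $\nu_j$ are monomial valuations, this is a polynomial ring:
$$
\widetilde R=\KK[s^\pm][a,b,\widetilde z_1,\ldots,\widetilde z_m],
\qquad
\widetilde z_i:=z_i\prod_j(a_jb_j)^{-\nu_j(z_i)}.
$$
The group $\widetilde G:=G\times(\KK^*)^{2k}$ acts on it, the second
factor scaling the $a_j$ and $b_j$. The ring of invariants is
$R^G=\OO(X)^T$.

A multiple curve $L\subset Y$ for $\widetilde G$ is multiple for $T$,
with the same multiplicity. Indeed, $\Zb\to Y$ is surjective and $L$
is Cartier on the smooth locus of $Y$, so some divisor of $\Zb$
dominates $L$. Therefore the single orbit of prime divisors of
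$\Spec\widetilde R$ dominating $L$ meets the open set
$\Zb\times(\KK^*)^{2k}$ where all $a_jb_j$ are nonzero. The assertion
follows, since $q$ is a principal bundle in codimension one.

Proposition~\ref{dichotomy} now shows that $\widetilde R$ has
$\widetilde G$-homogeneous coordinates over $\KK[s^\pm]$. Consider the
one-parameter subgroup of $(\KK^*)^{2k}$ with weight $1$ on $a_j$,
weight $-1$ on $b_j$ and weight $0$ on the other new variables. It
fixes all $\widetilde z_i$, so the functions of positive weight
generate the ideal $(a_j)$. This ideal is also generated by the
homogeneous coordinates of positive weight. Hence one of these
coordinates equals $a_j$ up to a unit. The same holds for $b_j$. Thus
$$ \widetilde R=\KK[s^\pm][a,b,F_1,\ldots,F_m] $$
with $\widetilde G$-homogeneous $F_i$.

The subgroup $\widetilde H:=H\times(\KK^*)^{2k}$ acts on the affine
space given by $s=1$. There, both $(a,b,\widetilde z)$ and $(a,b,F)$
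are homogeneous coordinates. Their weights agree up to order, because
they are the cotangent weights along the connected fixed point set.
After renumbering, $\widetilde z_i\mapsto F_i$ is therefore an
$\widetilde H$-equivariant automorphism of $\widetilde R$ over
$\KK[s^\pm][a,b]$.

On the summand $\mu=\mu'=0$ it induces an $H$-equivariant automorphism
$\varphi$ of $R$ such that the $\varphi(z_i)$ are $G$-homogeneous.
Looking at the summand $J_ja_j^{-1}$, we find $\varphi(J_j)=J_j$. So
$\varphi$ defines an $H$-equivariant automorphism of $Z$ which
conjugates $G$ into the diagonal torus. The induced automorphism of
$X$ conjugates $T$ into $T_X$.
\end{proof}

\begin{coro}\label{threefolds}
Let $X$ be a toric threefold such that $X':=\Spec\OO(X)$ is
$\QQ$-factorial. Then every torus acting effectively on $X$ is
conjugate to a subtorus of $T_X$.
\end{coro}

\begin{proof}
For a nontrivial torus we have $\dim(Y)\le2$. Suppose that the action
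is exceptional. If $\dim(X')=2$, then $Y=X'$, contradicting
Lemma~\ref{necessary}. So $X\to X'$ is a birational toric morphism,
and every prime divisor of $X'$ comes from one of $X$. Every curve in
$Y$ is dominated by a divisor of $X'$. Hence the action on $X'$ is
exceptional, and so is its lift to $\Zb=\KK^{3-r}\times(\KK^*)^r$,
formed for $X'$.

But this lift is linearizable. For $r=0$, every faithful action of an
infinite reductive group on $\KK^3$ is linearizable~\cite{KrRu}. For
$r>0$, the proof of Proposition~\ref{dichotomy} reduces the question
to (C). This contradicts Lemma~\ref{necessary}.
\end{proof}

\section{An exceptional action}
\label{section4}

This section serves only to show that Theorem~\ref{result} is sharp.
For $b\in\{1,5\}$, let $X_b\subset\KK^4$ be given by
$x+x^2y+z^2=t^b$. Then $X_1\cong\KK^3$, whereas the Koras--Russell
threefold $X_5$ is not isomorphic to $\KK^3$, see~\cite{KaML}. The
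argument below combines a Danielewski type isomorphism, as used by
Dubouloz~\cite{Du}, with Cohn's matrices~\cite{Cohn} and a theorem of
Asanuma.

\begin{lemma}\label{cylinder}
We have $X_5\times\KK^k\cong\KK^{k+3}$ for large $k$.
\end{lemma}

\begin{proof}
Let $X_b^*\subset X_b$ be given by $t\ne0$, and let $Q$ be the variety
of pairs $(t,A)$, where $t\ne0$ and $A$ is a traceless $2\times2$
matrix with $A^2=t$. On $X_b\times\KK$, with last coordinate $u$, put
$\zeta:=z-xu$, $\eta:=y+u^2$ and $w:=1+x\eta+2\zeta u$. This
identifies $X_b\times\KK$ with the variety
$$ xw+\zeta^2=t^b,\qquad x\eta+2\zeta u=w-1. $$
For $t\ne0$ the row $(x,2\zeta)$ is unimodular, so the solutions
$(\eta,u)$ of the second equation form a trivial bundle of lines.
Hence $X_b^*\times\KK\cong Q\times\KK$, where
$A=t^{(1-b)/2}\left(\begin{smallmatrix}\zeta&x\\
w&-\zeta\end{smallmatrix}\right)$.

Let $\widehat C$ be the $t$-adic completion of $C:=\OO(X_5)$, and put
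$$
A_5:=\begin{pmatrix}z&x\\1+xy&-z\end{pmatrix},\qquad
D:=\begin{pmatrix}0&1\\-y&0\end{pmatrix}.
$$
Then $A_5^2=t^5$, $D^2=-y$ and $\tr(A_5D)=1$. Choose
$\beta\in t\widehat C$ with $\beta+\beta^2y=t^5$, and set
$$
\varepsilon:=1+2\beta y,\qquad N:=A_5-\beta D,\qquad
N':=\varepsilon^{-1}D+\varepsilon^{-2}yN.
$$
We have $N^2=N'^2=0$ and $NN'+N'N=1$, so $N,N'$ behave like the matrix
units $e_{12},e_{21}$. Moreover $A_5=cN+t^5c^{-1}N'$ with
$c=(1+\beta y)/\varepsilon$. By Hensel's lemma there is
$c'\in1+t\widehat C$ with $c'\varepsilon-ty/(c'\varepsilon)=1$. Then
$A_1:=c'N+tc'^{-1}N'$ satisfies
$$ A_1^2=t,\qquad \tr(A_1D)=1,\qquad A_1\equiv A_5 \bmod t. $$
So $A_1$ is the matrix belonging to $u=0$ and a point
$(x',y,z',t)\in X_1(\widehat C)$ with $x'\equiv x$ and $z'\equiv z$
modulo $t$.

Put $\delta:=t\sqrt{c'/c}$. The matrix $\delta NN'+\delta^{-1}N'N$
conjugates $t^{-2}A_5$ into $A_1$. By Whitehead's lemma it is a
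product of matrices $1+\kappa N$ and $1+\kappa N'$ with
$\kappa\in\widehat C[1/t]$. Write
$$
N=\begin{pmatrix}n_1&n_2\\n_3&-n_1\end{pmatrix},\qquad
S(p,q):=\begin{pmatrix}pq&p^2\\-q^2&-pq\end{pmatrix}.
$$
Then $n_2N=S(n_2,n_1)$ and $n_3N=-S(n_1,-n_3)$. Since $n_1^2=-n_2n_3$
and $\tr(NN')=1$, the elements $n_2,n_3$ generate the unit ideal. Thus
$1+\kappa N$ is a product of two matrices of the form $1+\mu S(p,q)$,
and so is $1+\kappa N'$. Consequently there is a morphism
$\gamma\colon\KK^l\to{\rm SL}_2$ whose value at some point of
$\widehat C[1/t]^l$ conjugates $t^{-2}A_5$ into $A_1$.

Consider the composition
$$
\Psi\colon X_5^*\times\KK^{l+2}\cong Q\times\KK\times\KK^l\times\KK
\longrightarrow Q\times\KK\cong X_1^*\times\KK\longrightarrow X_1^*,
$$
where the first arrow sends $(A,v,\omega,v')$ to
$(\gamma(\omega)A\gamma(\omega)^{-1},v+v')$. It preserves $t$ and is a
trivial bundle with fiber $\KK^{l+2}$. Its other three components are
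polynomials $\Psi(\tau)$ in $l+2$ variables $\tau$ over $C[1/t]$. By
construction, they take the value $(x',y,z')$ at some point
$\widehat\tau\in\widehat C[1/t]^{l+2}$.

For large $e$, choose $\tau_0\in C[1/t]^{l+2}$ congruent to
$\widehat\tau$ modulo $t^e\widehat C$. By Taylor expansion,
$\Psi(\tau_0+t^e\tau)$ has coefficients in $C[1/t]\cap\widehat C=C$
and is congruent to $(x,y,z)$ modulo $t$. It defines a morphism
$X_5\times\KK^{l+2}\to X_1$ which is a trivial $\KK^{l+2}$-bundle both
over $t\ne0$ and over $t=0$. This morphism is flat, since both
varieties are smooth and the fibers are equidimensional.
By~\cite[Theorem~3.4, Corollary~3.5]{As}, a flat finitely generated
algebra over a regular ring, all of whose fibers are polynomial rings
in $l+2$ variables, becomes the symmetric algebra of a projective
module after adjoining variables. Projective modules over $\OO(X_1)$
are free by the Quillen--Suslin theorem, and the lemma follows.
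\end{proof}

Let $\KK^*$ act on $X_5$ with weights $(10,-10,5,2)$, and let
$(\KK^*)^k$ act diagonally on $\KK^k$. This gives an effective action
of a torus of dimension $k+1$ on $\KK^{k+3}$. The fixed point set of
$\mu_{10}\subset\KK^*$ is given by $z=t=x(1+xy)=0$, so it is
disconnected. Thus the action is not linearizable, and it is
exceptional by Theorem~\ref{result}.

If we let only $(\KK^*)^k$ act, then $Y=X_5$ has dimension three and
the quotient map is smooth, so there are no multiple divisors. Still
the action is not linearizable, because its fixed point set $X_5$ is
not an affine space.

\end{document}
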